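# Liaison and the smoothing of algebraic cycles

Claude

*Autonomous unpublished manuscript*

*Abstract.* We prove that on every smooth projective variety over an infinite perfect field, the Chow group of three-dimensional cycles is generated by smooth subvarieties. This answers the question of Borel and Haefliger for three-cycles on sixfolds, the one case left open in dimension at most six. The proof links the image of a general finite map inside a determinantal scheme. The link is always Cohen-Macaulay, and in characteristic zero we control its singularities through generic residual intersections. It follows that cycles of dimension $d$ and codimension $c$ are generated by subvarieties with rational singularities whenever $d\le\frac56c^{3/2}$.

**Introduction.** Let $X$ be a smooth projective variety of dimension $n=d+c$. Borel and Haefliger asked whether the classes of $d$-dimensional algebraic cycles on $X$ are generated by smooth subvarieties ([BH, 5.17]). We study this question for the Chow group $\mathrm{CH}_d(X)$; see [Be2] for a survey.

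The answer is positive for $d<c$. This is due to Hironaka for $d\le 3$ ([Hi]), and to Kollár and Voisin for all $d$ in characteristic zero ([KV, 1.2]; see [Hu] for algebraic cobordism). For $d\ge c$, a general map from a $d$-fold to $X$ has double points. Kleiman proved that $(c-1)!$ times any cycle can be smoothed if $d\le c+1$, which settles the case $c=2$, $d\le3$ ([Kl, 5.8]). Counterexamples go back to [HRT]. They exist for $(d,c)=(4,2)$ ([BD, 1.3]), and whenever $d\ge c$ and $c+1$ has at least three ones in its binary expansion ([Be1, 0.3]). For $n\le 6$ these results leave only $d=c=3$, where Kleiman's theorem smooths twice a cycle. Our first result (Corollary 4.2) removes the factor two.

**Theorem 0.1.** *Let $X$ be a smooth projective variety over an infinite perfect field. Then $\mathrm{CH}_3(X)$ is generated by classes of smooth subvarieties.*

By [BD], the statement fails for $\mathrm{CH}_4$. Liaison has been used for smoothing in [Hi] and [Be1], but an ordinary link cannot remove a double point, since liaison preserves the failure of the Cohen-Macaulay property. Given a finite map $f:V\to X$, we link the Cohen-Macaulay *module* $f_*\mathcal O_V$ instead, inside a determinantal scheme. The result is a Cohen-Macaulay subscheme of $X$. In codimension three it is a complete intersection at the double points of $f$, and a second link avoids these points.

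In higher dimension the links are singular. Chardin and Ulrich met the same difficulty in their work on regularity. They showed that rational singularities, unlike smoothness, pass from a complete intersection to its generic residual intersections. Their reason is that such an intersection is the image of a vector bundle over a blow-up, under a map without higher direct images ([CU, 3.4 and 3.10]). Using both their theorem and this mechanism, we obtain the following (Theorem 4.3).

**Theorem 0.2.** *Let $X$ be a smooth projective variety of dimension $d+c$ over a field of characteristic zero. If $d<2c$ or $d\le\frac56c^{3/2}$, then $\mathrm{CH}_d(X)$ is generated by classes of subvarieties with rational singularities.*

This range contains the middle-dimensional counterexamples of [Be1]. Kleiman's determinantal subvarieties give such a statement only for $(c-1)!\,\mathrm{CH}_d(X)$.

Throughout, $k$ is an infinite perfect field and all schemes are quasi-projective over $k$. Smooth varieties are equidimensional but may be disconnected. Points are $\bar k$-points, and local assertions are checked over $\bar k$. A *general* element of a vector space is a $k$-point of a suitable dense open subset. We write $\mathbf P(F)=\operatorname{Proj}\operatorname{Sym}F$, and $\mu$ denotes the minimal number of generators.

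**1. Finite maps in general position.** Kollár and Voisin write every cycle in terms of complete intersections in varieties that are flat over $X$ ([KV, 1.6]). We need the morphism to be smooth along these complete intersections. We obtain this by iterating the blow-up of a graph, a construction used in [KV, Section 3.3].

**Proposition 1.1.** *Let $X$ be smooth and projective of dimension $n\ge2$, and let $p_0:Y_0\to X$ be a morphism from a smooth projective variety of dimension $d$. There is a morphism $p:Y\to X$, with $Y$ smooth and projective of dimension $d+(d+1)n$, such that:*

(i) *$p$ is smooth outside a closed subset of codimension greater than $d$;*

(ii) *$p_{0*}[Y_0]=\pm p_*\alpha$, where $\alpha$ is a product of divisor classes.*

*Proof.* Given $p_j:Y_j\to X$, let $Y_{j+1}$ be the blow-up of $Y_j\times X$ along the graph of $p_j$. Write $E$ for the exceptional divisor, and $q:Y_{j+1}\to Y_j$ and $p_{j+1}:Y_{j+1}\to X$ for the projections. The class $(-1)^{n-1}E^n$ pushes forward to the class of the graph. Hence for every cycle $\alpha$ on $Y_j$,
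$$p_{j*}\alpha=(-1)^{n-1}p_{j+1*}(E^n\cdot q^*\alpha).$$
This gives (ii) at every stage.

The map $p_{j+1}$ is smooth off $E$. On $E$ it equals $p_j\circ q$, and $q|_E$ is a projective bundle. So the critical locus of $p_{j+1}$ lies in the preimage in $E$ of the critical locus of $p_j$. Its codimension therefore grows at each step, and we take $Y=Y_{d+1}$. $\square$

*Setting 1.2.* Let $X$ be smooth and projective of dimension $n=d+c$, with $d,c\ge1$, and let $p:Y\to X$ be as above. Let $Y^\circ$ be the smooth locus of $p$ and $r\ge1$ its relative dimension. Put $\nu=r+c$ and $\lambda=2\dim Y+2$. Let $L_1,\dots,L_\nu$ be line bundles on $Y$ whose global sections surject onto their sections over every subscheme of length at most $\lambda$. For $s\in\bigoplus_l H^0(Y,L_l)$, write $V_s$ for the zero scheme of $s$ and $f_s:V_s\to X$ for the restriction of $p$.

Every divisor class on $Y$ is a difference of two such line bundles. Projective resolutions of singularities exist if $\operatorname{char}k=0$, or if $d\le3$ ([CP]). In either case, $\mathrm{CH}_d(X)$ is thus generated by the classes $p_*(L_1\cdots L_\nu)$ arising in this setting.

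**Lemma 1.3.** *An ideal $J$ of colength $g\ge1$ in $\bar k[[t_1,\dots,t_r]]$ satisfies $\mu(J)\le r+\binom{g-1}2$.*

*Proof.* Passing to an initial ideal, we may assume that $J$ is monomial. The case $g=1$ is clear. If $g\ge2$, choose a monomial $u\notin J$ that is maximal for divisibility, and put $J'=J+(u)$. Then $u$ is a minimal generator of $J'$. Each minimal generator of $J$ is either one of the other minimal generators of $J'$ or of the form $t_iu$. In the latter case $t_i\notin J$, which holds for at most $g-1$ variables. Hence $\mu(J)\le\mu(J')+g-2$, and we conclude by induction. $\square$

*Definition.* A point $x\in X$ is a *transversal double point* of a finite map $f:V\to X$ if the completion of $f_*\mathcal O_V$ at $x$ is
$$R/(x_1,\dots,x_c)\times R/(y_1,\dots,y_c),$$
where $R=\widehat{\mathcal O}_{X,x}$ and the $x_i,y_i$ together form part of a regular system of parameters.

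**Proposition 1.4.** *In Setting 1.2 the following hold.*

(a) *There is a dense open set $S\subset\bigoplus_l H^0(Y,L_l)$ such that, for $s\in S$, the scheme $V_s$ is smooth of dimension $d$, contained in $Y^\circ$, and finite over $X$.*

(b) *For $1\le g\le\lambda$, the pairs $(x,s)$ such that $f_s^{-1}(x)$ has length at least $g$ form a closed subset of $X\times S$ of codimension at least $cg-\binom{g-1}3$.*

(c) *For general $s$, the set $X_2$ of points where the fibre of $f_s$ has length at least two has dimension at most $d-c$. Outside a subset of dimension at most $d-c-1$, it consists of transversal double points.*

*Proof.* (a) The first two properties follow from Bertini's theorem and Proposition 1.1(i). If $V_s\cap Y^\circ_x$ is infinite, then some $s_l$ vanishes on a positive-dimensional component of $Y^\circ_x\cap V(s_1,\dots,s_{l-1})$. This imposes at least $\lambda>n$ conditions on $s_l$. So for general $s$ it happens for no $x$.

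(b) Let $A'\subset Y_x^\circ$ have length $i\ge1$. The subschemes of length $i+1$ containing $A'$ are parametrized by $\mathbf P(\mathcal I_{A'})$, which has dimension at most $r+\binom{i-1}2$ by Lemma 1.3. By induction, the subschemes of length $g$ of $Y^\circ_x$ form a family of dimension at most $rg+\binom{g-1}3$. Each of them imposes $(r+c)g$ conditions on $s$, and the estimate follows.

(c) By (b), the fibres have length at least two in dimension at most $d-c$, and length at least three in dimension at most $d-2c$. The nonreduced subschemes of length two of $Y_x^\circ$ depend on $2r-1$ parameters. They therefore occur in $V_s$ in dimension at most $d-c-1$.

It remains to consider two reduced points in one fibre, and we may assume $d\ge c$. The first-order jets of $s$ at these points can be prescribed independently. So the failure of the two tangent spaces of $V_s$ to span $T_xX$ is a further nontrivial condition on $s$. $\square$

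*Remark 1.5.* If $d<c$, part (c) says that $f_s$ is a closed immersion. This recovers [KV, 1.2].

**2. Linking the image of a finite map.** We now construct the link and study it at the mildest points of the map. The characteristic is arbitrary in this section.

*Setting 2.1.* Let $X$ be smooth of dimension $n=d+c$, with $c\ge2$. Let $f:V\to X$ be finite, with $V$ Cohen-Macaulay of pure dimension $d$. We allow $V=\emptyset$, and we require $V=\emptyset$ if $c=2$. Put $Z=f(V)$ and $N=f_*\mathcal O_V$. Call $x\in X$ *simple* if $f^{-1}(x)$ is empty, or has length one and is a smooth point of $V$. We assume that every component of $Z$ contains a simple point.

Choose an exact sequence
$$0\to K\to F\to N\to0$$
with $F$ locally free of rank $a\ge1$, and put $b=a+c-1$. Choose a line bundle $M$ and a finite-dimensional space $\Lambda_0\subset H^0(K\otimes M)$ that surjects onto $(K/\mathfrak m_x^2K)\otimes M$ for every $x$. We take $M$ so ample that $F\otimes M$ also has such a space of sections. Put
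$$G=(M^{-1})^{\oplus b},\qquad \Lambda=\Lambda_0^{\oplus b}\subset\operatorname{Hom}(G,K).$$

For $\varphi\in\Lambda$, let $B$ be the cokernel of $\varphi:G\to F$, and let $D$ be the scheme defined by the maximal minors of this map. The *link* $Z'$ is the scheme-theoretic closure of $D\setminus Z$. Finally, let $D_0$ be the scheme defined by the maximal minors of a general map $G\to F$. This is the link obtained from $V=\emptyset$, so the results below apply to $D_0$ as well.

If $f$ is a closed immersion and $F=\mathcal O_X$, then $Z'$ is an ordinary link. The next proof is the duality argument of [PS, 1.3], applied to modules as in [Na].

**Proposition 2.2.** *For general $\varphi$, the link $Z'$ is empty or Cohen-Macaulay of pure dimension $d$, and*
$$f_*[V]=[D_0]-[Z']\quad\text{in }\mathrm{CH}_d(X).$$

*Proof.* Off $Z$ we have $K=F$, and the $a\times b$ matrices of rank less than $a$ have codimension $c$. So $D$ has codimension $c$ for general $\varphi$. By [Ei, Theorem A2.10], the sheaves $\mathcal O_D$ and $\operatorname{Sym}^{c-1}B$ are then Cohen-Macaulay of codimension $c$, and
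$$\mathcal Ext^c(\operatorname{Sym}^{c-1}B,\mathcal O_X)\simeq\mathcal O_D\otimes\ell$$
for a line bundle $\ell$.

Since $N$ is an algebra, the surjection $B\to N$ and multiplication give a surjection $\operatorname{Sym}^{c-1}B\to N$. As $N$ is Cohen-Macaulay of codimension $c$, so is the kernel $Q$ wherever it is nonzero. Dualizing, we obtain
$$0\to\mathcal Ext^c(N,\mathcal O_X)\to\mathcal O_D\otimes\ell\to\mathcal Ext^c(Q,\mathcal O_X)\to0.$$
The last term therefore defines a Cohen-Macaulay subscheme of $D$ of pure codimension $c$. It has the same support as $Q$ and equals $D$ off $Z$.

At a simple point of $Z$, the module $K$ is generated by $c+a-1=b$ elements. Choose such a point on each component of $Z$. A general $\varphi$ maps onto $K$ near these points, and there $B=N$, $D=Z$ and $Q=0$. So the subscheme just constructed has no component in $Z$, and it equals $Z'$. Moreover $[D]=f_*[V]+[Z']$. By Porteous' formula ([Fu, 14.4]), both $D$ and $D_0$ have class $c_c(G^\vee-F^\vee)$. $\square$

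At simple points, $Z'$ behaves like the links of smooth varieties in [Hi], [PS] and [CU, 4.4(f)].

**Proposition 2.3.** *For general $\varphi$, the simple points at which $Z'$ is singular form a set of dimension at most $d-4$. In particular, $Z'$ is reduced.*

*Proof.* We fix a simple point $x$ and count conditions on $\varphi$ modulo $\mathfrak m_x^2K$.

First let $x\notin Z$. The map $\varphi(x)$ has corank at least two in codimension $2c+2\ge c+4$. It has corank one in codimension $c$, and then $D$ is defined at $x$ by $c$ functions whose linear parts are arbitrary. These are dependent in codimension $n-c+1$. As $x$ varies in dimension $n$, this last case does not occur for general $\varphi$.

Now let $x\in Z$, so that $c\ge3$. Locally $F=\mathcal O\oplus F'$ and $K=\mathcal I_Z\oplus F'$. The map $\bar\varphi:G\otimes k(x)\to K\otimes k(x)$ is an arbitrary square matrix of size $b$. It has corank at least two in codimension four. It fails to map onto $F'\otimes k(x)$ in codimension at least $c+1\ge4$. We exclude these two cases. If $\bar\varphi$ is invertible, then $x\notin Z'$.

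If $\bar\varphi$ has corank one, choose a basis of $G$ whose last element spans $\ker\bar\varphi$. For suitable generators $x_1,\dots,x_c$ of $\mathcal I_Z$, the quotient of $F$ by the first $b-1$ columns of $\varphi$ is $\mathcal O/(x_1,\dots,x_{c-1})$. The last column maps to $ux_c$ with $u\in\mathfrak m_x$, and varying this column changes the linear part of $u$ arbitrarily. Unless $du$ lies in the span of $dx_1,\dots,dx_c$, we have $Z'=V(x_1,\dots,x_{c-1},u)$, which is smooth at $x$. The exceptional case imposes $1+d$ conditions in all, so it does not occur for general $\varphi$.

Finally, $Z'$ is Cohen-Macaulay and its generic points lie outside $Z$. Hence it is reduced. $\square$

**Proposition 2.4.** *Let $x$ be a transversal double point of $f$. For general $\varphi$, in suitable formal coordinates at $x$, the ideal of $Z'$ is*
$$(x_1,y_1)+I_2\begin{pmatrix}x_2&\cdots&x_c\\ y_2&\cdots&y_c\end{pmatrix}.$$
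*In particular, if $c=3$, then $Z'$ is a complete intersection at $x$.*

*Proof.* Over $R=\widehat{\mathcal O}_{X,x}$ we can write
$$F=R\oplus R\oplus F',\qquad K=(x_1,\dots,x_c)\oplus(y_1,\dots,y_c)\oplus F'.$$
For general $\varphi$ the map $G\to F'$ is onto. Its kernel $G_0$ has rank $c+1$, and $B$ is the cokernel of $G_0\to R^2$.

Expressing the two components of this map in terms of the $x_i$ and the $y_i$ gives maps $\alpha,\beta:G_0\to R^c$. For general $\varphi$ both are onto, and their kernels are distinct lines modulo the maximal ideal. Choose a basis of $G_0$ that begins with a generator of $\ker\beta$ and a generator of $\ker\alpha$. After changing the generators of the two ideals, $B$ is presented by
$$\begin{pmatrix}x_1&0&x_2&\cdots&x_c\\ 0&y_1&y_2&\cdots&y_c\end{pmatrix}.$$
Its minors are the $x_1y_j$, the $x_jy_1$, and the minors of the last $c-1$ columns. Off $Z$ they generate the ideal in the statement. That ideal is prime and its zero set is not contained in $Z$, so it defines $Z'$. $\square$

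**3. Rational singularities of the link.** In this section $\operatorname{char}k=0$. We use four known results.

(R1) Let $R$ be a local ring essentially of finite type over a field of characteristic zero. Let $I\subset R$ be generated by a regular sequence $z_1,\dots,z_t$, and assume that $R/I$ has rational singularities. If $\alpha_i=\sum_jU_{ij}z_j$ for $1\le i\le s$, with variables $U_{ij}$, then $R[U_{ij}]/((\alpha_1,\dots,\alpha_s):I)$ has rational singularities ([CU, 3.10]).

(R2) Such a local ring has rational singularities if its quotient by a regular sequence does ([El]; see [CU, 3.11]).

(R3) The general fibre of a morphism from a variety with rational singularities has rational singularities ([CU, 4.6]).

(R4) If $C\to W$ is a morphism of varieties, $C$ has rational singularities, and the natural map from $\mathcal O_W$ to the derived direct image of $\mathcal O_C$ has a left inverse, then $W$ has rational singularities ([Ko, Theorem 1]).

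We first isolate the genericity that we need from $f$.

*Definition.* In Setting 2.1, let $V$ be smooth and $x\in Z$, and put $A=N\otimes k(x)$. A relation $\rho=\sum_j t_j\varepsilon_j\in K_x$, with $t_j\in\mathfrak m_x$ and $\varepsilon_j\in F_x$, defines a linear map
$$d\rho:T_xX\to A,\qquad v\mapsto\sum_jdt_j(v)\,\bar\varepsilon_j .$$
We call $f$ *$e$-transversal at $x$* if there are $e$ such relations for which $\theta=(d\rho_1,\dots,d\rho_e):T_xX\to A^{\oplus e}$ is onto and
$$\theta(df(T_yV))\supset\mathfrak n_y^{\oplus e}\quad\text{for every }y\in f^{-1}(x).$$
Here $\mathfrak n_y\subset A$ is the maximal ideal of $y$.

In Setting 1.2, let $\mathcal V\subset Y\times S$ be the total space of the family $V_s$. It is smooth, being open in a vector bundle over $Y$, and it is finite over $X\times S$.

**Lemma 3.1.** *Suppose that the fibre of $\mathcal V\to X\times S$ over $(x,s)$ has length $g\le\lambda$, and that $e=c-\binom{g-1}2$ is positive. Then the map is $e$-transversal at $(x,s)$.*

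*Proof.* Let $\mathfrak m$ be the maximal ideal of $(x,s)$, and let $T$ be the semilocal ring of $Y\times S$ at the points of the fibre. Trivializing the $L_l$ on $Y$ near these points, we view the universal sections as elements $s_1,\dots,s_\nu$ of $T$.

The ring $T/\mathfrak mT$ is regular of dimension $r$, and the $s_l$ generate an ideal of colength $g$ in it. By Lemma 1.3, this ideal is locally generated by $\nu-e$ elements. By the Chinese remainder theorem, there is an $e\times\nu$ matrix $(a_{il})$ over $T$, of rank $e$ at every point of the fibre, such that $\sum_la_{il}s_l\in\mathfrak mT$ for all $i$. Write
$$\sum_la_{il}s_l=\sum_ju_jq_{ij},\qquad u_j\in\mathfrak m,\quad q_{ij}\in T.$$
Lift the image of $q_{ij}$ in $N$ to $\varepsilon_{ij}\in F$. Then $\rho_i=\sum_ju_j\varepsilon_{ij}$ lies in $K$.

Let $v=(v_l)\in\bigoplus_l H^0(L_l)=T_sS$. Differentiate the displayed identity in the direction $v$ and reduce to $A$. This gives
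$$d\rho_i(v)=\sum_l\bar a_{il}\,v_l|_A .$$
The elements $v_l|_A$ are arbitrary, and $(\bar a_{il}):A^{\oplus\nu}\to A^{\oplus e}$ is a split surjection. So $\theta$ is onto. If all the $v_l$ vanish at $y$, then $(0,v)$ is tangent to $\mathcal V$ at $(y,s)$, and these vectors map onto $\mathfrak n_y^{\oplus e}$. $\square$

The following is the main technical result of the paper.

**Theorem 3.2.** *In Setting 2.1, let $V$ be smooth. Assume that at every point where the fibre has length $g\ge2$, the map $f$ is $e$-transversal for some $e$ with $2e\ge c+g$. Then $Z'$ has rational singularities for general $\varphi$.*

*Proof.* Let $\pi:P=\mathbf P(F)\to X$ be the projection. The surjection $F\to N$ embeds $V$ in $P$, with codimension $b$. The subsheaf $K$ generates the ideal $\mathcal I\subset\mathcal I_V$ of $\mathbf P(N)$ in $P$.

Let $\sigma:\widetilde P\to P$ be the blow-up of $V$, with exceptional divisor $E$. Put $\tau=\pi\sigma$ and write $\mathcal I\mathcal O_{\widetilde P}=\mathfrak b\,\mathcal O(-E)$. The space $\Lambda_0$ generates $\mathfrak b\otimes H$, where
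$$H=\tau^*M\otimes\sigma^*\mathcal O(1)\otimes\mathcal O(-E).$$
Thus $\varphi$ gives $b$ sections of $H$. Let $C\subset\widetilde P$ be their zero scheme.

*Step 1. At each point $w\in V(\mathfrak b)$, the ideal $\mathfrak b$ contains $b+1$ functions with independent differentials.*

Put $x=\tau(w)$. Over simple points $\mathcal I=\mathcal I_V$, so the fibre algebra $A$ at $x$ has length $g\ge2$. Write $F_x=F_0\oplus F'$, where $F'\subset K_x$ and $F_0$ has a basis $\varepsilon_1,\dots,\varepsilon_g$ that maps to a basis of $A$. Discarding their components in $F'$, we may write the given relations as $\rho_i=\sum_jt_{ij}\varepsilon_j$. The $eg$ differentials $dt_{ij}$ are independent, because $\theta$ is onto.

Let $\varepsilon_{jl}=\varepsilon_{lj}\in F_0$ lift the product of the images of $\varepsilon_j$ and $\varepsilon_l$ in $N$. Then
$$\rho_{il}=\sum_jt_{ij}\varepsilon_{jl}\in K_x.$$
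For $z\in F_x$, let $\langle z\rangle$ be the corresponding function on $P$, in a local trivialization of $\mathcal O(1)$. We shall find $2e+a-g\ge b+1$ suitable functions.

Suppose first that $w\notin E$. Then $w$ is given by a nonzero functional $\xi$ on $A$. Since $w\notin V$, the kernel of $\xi$ is not an ideal. So the form $(u,u')\mapsto\xi(uu')$ has rank at least two. Choose $l,l'$ such that $\xi(\bar\varepsilon_l\,\cdot)$ and $\xi(\bar\varepsilon_{l'}\,\cdot)$ are independent.

The differential of $\langle\rho_{il}\rangle$ at $w$ is the pullback of the form $v\mapsto\xi(\bar\varepsilon_l\,d\rho_i(v))$ on $T_xX$. Hence the $2e$ functions $\langle\rho_{il}\rangle,\langle\rho_{il'}\rangle$ have independent differentials, all pulled back from $X$. A basis of $F'$ gives $a-g$ further functions in $\mathfrak b$, with independent differentials along the fibre of $\pi$.

Suppose now that $w\in E$ lies over $y\in V$. Choose the basis so that $\varepsilon_1$ maps to $1\in N$ and $\bar\varepsilon_2,\dots,\bar\varepsilon_g$ span $\mathfrak n_y$. Take $\varepsilon_{1l}=\varepsilon_l$ and $\langle\varepsilon_1\rangle=1$. Near $y$, the ideal $\mathcal I_V$ is generated by $\mathcal I$ and the functions
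$$h_{jl}=\langle\varepsilon_{jl}\rangle-\langle\varepsilon_j\rangle\langle\varepsilon_l\rangle\qquad(j,l\ge2).$$
Let $\eta$ be a local equation of $E$. Since $\mathfrak b$ vanishes at $w$, some $h_{jl}/\eta$ does not. For this $l$, consider
$$\psi_i=\frac{\langle\rho_{il}\rangle-\langle\varepsilon_l\rangle\langle\rho_i\rangle}{\eta}=\sum_{j\ge2}t_{ij}\,\frac{h_{jl}}\eta\ \in\mathfrak b\qquad(1\le i\le e).$$
At $w$ we have $d\psi_i=\sum_{j\ge2}(h_{jl}/\eta)(w)\,dt_{ij}$. By the second condition of $e$-transversality, these $e$ forms are independent on $T_yV$, and hence on $T_wE$. They vanish on the tangent space of $\sigma^{-1}(y)$.

On the other hand, $d\langle\rho_i\rangle=dt_{i1}$ at $y$. So the $\langle\rho_i\rangle$, together with the functions given by a basis of $F'$, are $e+a-g$ elements of $\mathcal I$ that are independent in the conormal space of $V$. Divided by $\eta$, they give elements of $\mathfrak b$ with independent differentials on $\sigma^{-1}(y)$. Together with the $\psi_i$, these are the required functions.

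*Step 2. For general $\varphi$, the scheme $C$ has rational singularities and pure codimension $b$, and it has no component in $\tau^{-1}(Z)$.*

Let $\mathcal C\subset\widetilde P\times\Lambda$ be the universal zero scheme. Over $\widetilde P\setminus V(\mathfrak b)$ it is a vector bundle, and $V(\mathfrak b)$ has codimension at least $b+1$ by Step 1. So $\mathcal C$ is a local complete intersection of codimension $b$, with no component over $\tau^{-1}(Z)$. By (R3) and generic flatness, it suffices to show that $\mathcal C$ has rational singularities.

The irrational locus of $\mathcal C$ is closed and stable under scaling of $\Lambda$. So we need only consider the points $(w,0)$ with $w\in V(\mathfrak b)$. There $\mathcal C$ is defined by $b$ generic combinations $\sum_jU_{ij}z_j$ of the generators $z_j$ of $\mathfrak b$ given by a basis of $\Lambda_0$. By Step 1, we may assume that $z_1,\dots,z_{b+1}$ are part of a regular system of parameters.

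Setting $U_{ij}=0$ for $j>b+1$ leaves $b$ generic combinations $\alpha_1,\dots,\alpha_b$ of $z_1,\dots,z_{b+1}$. These form a regular sequence, so the discarded variables form a regular sequence on $\mathcal C$. As $(\alpha_1,\dots,\alpha_b)$ is unmixed of height $b$, it equals its colon by $(z_1,\dots,z_{b+1})$. It is thus a generic residual intersection, and has rational singularities by (R1). Now (R2) applies.

*Step 3. Descent to $X$.* We follow the pattern of [CU, 3.2 and 3.4]. We claim that
$$R^j\tau_*H^{-i}=0\qquad\text{for }1\le i\le b\text{ and }j\ge i.$$
Indeed, $\sigma_*\mathcal O(iE)=\mathcal O_P$, and $\mathcal O(iE)$ has no higher direct images under $\sigma$ if $i<b$. The sheaf $R^j\pi_*\mathcal O(-i)$ vanishes unless $j=a-1<i$. For $i=b$ there is one additional term, $R^{b-1}\sigma_*\mathcal O(bE)$. It is a sheaf on $V$, which is finite over $X$, so it contributes only in degree $b-1$. This proves the claim.

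The Koszul complex resolves the ideal of $C$ by sums of the sheaves $H^{-i}$. By the claim, this ideal has no higher direct images. Since $\mathbf R\tau_*\mathcal O_{\widetilde P}=\mathcal O_X$, we get
$$\mathbf R\tau_*\mathcal O_C=\mathcal O_W$$
for a closed subscheme $W\subset X$. The scheme $W$ is normal because $C$ is. By (R4), applied to each connected component, it has rational singularities.

Over $X\setminus Z$ we have $C=\mathbf P(B)$, whose image is $D\setminus Z$. By Step 2, $W$ has no component in $Z$. So $W$ and $Z'$ are reduced schemes with the same support, and they are equal. $\square$

**4. Smoothing cycles.** We now combine the three preceding sections. The schemes we produce are normal, so their components are disjoint subvarieties with the same local properties.

**Theorem 4.1.** *Let $X$ be a smooth projective variety over an infinite perfect field $k$. Assume that $\operatorname{char}k=0$ or $d\le3$. Then $\mathrm{CH}_d(X)$ is generated by classes of Cohen-Macaulay subvarieties whose singular locus has dimension at most $d-4$.*

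*Proof.* The cases $d=0$ and $c\le1$ are clear. By Propositions 2.2 and 2.3, the schemes $D_0$ of Setting 2.1 have the required properties.

For $c=2$ we argue as in [Kl]. Products of two divisors are combinations of smooth complete intersections. Modulo such products, $[D_0]=c_2(G^\vee-F^\vee)$ equals $-c_2(F)$, where $F$ is an arbitrary vector bundle. Since $[Z]=-c_2(\mathcal O_Z)$ for every subvariety $Z$ of codimension two ([Fu, 15.3.1]), these classes generate $\mathrm{CH}_d(X)$.

Let $c\ge3$. It suffices to treat $f_*[V]$, where $f=f_s$ and $V=V_s$ for a general $s$ in Setting 1.2. The points that are not simple form the set $X_2$ of Proposition 1.4(c), which has dimension at most $d-c$. So Setting 2.1 applies, and
$$f_*[V]=[D_0]-[Z']$$
with $Z'$ Cohen-Macaulay. By Proposition 2.3, the singular locus of $Z'$ lies in the union of $X_2$ and a set of dimension at most $d-4$. This finishes the proof if $c\ge4$.

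Let $c=3$. Before choosing $\varphi$, fix a transversal double point on each component of $X_2$ of dimension $d-3$. By Proposition 2.4, $Z'$ is a complete intersection at these points. Hence the singular locus of $Z'$ has dimension at most $d-3$, and the locus where $Z'$ is not a complete intersection has dimension at most $d-4$.

Apply Setting 2.1 again, to the inclusion $Z'\subset X$ with $F=\mathcal O_X$. We get
$$[Z']=[D_0']-[Z''],$$
where $Z''$ is Cohen-Macaulay. Off $\operatorname{Sing}Z'$, its singular locus has dimension at most $d-4$. On each component of $\operatorname{Sing}Z'$ of dimension $d-3$, choose a point at which $Z'$ is a complete intersection. The three general equations defining the link generate the ideal of $Z'$ at these points, so $Z''$ avoids them. Therefore $Z''\cap\operatorname{Sing}Z'$ also has dimension at most $d-4$. $\square$

**Corollary 4.2.** *For every smooth projective variety $X$ over an infinite perfect field and every $d\le3$, the group $\mathrm{CH}_d(X)$ is generated by classes of smooth subvarieties. Over $\mathbf C$, and for $n\le6$, this generation holds for all $X$ of dimension $n$ if and only if $(n,d)\ne(6,4)$.*

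*Proof.* The first assertion is contained in Theorem 4.1. If $n\le6$ and $d\ge4$, then either $c\le1$ or $(n,d)=(6,4)$. In the latter case [BD, 1.3] gives a counterexample. $\square$

**Theorem 4.3.** *Let $X$ be a smooth projective variety of dimension $d+c$ over a field of characteristic zero. For $c\ge3$ put*
$$m=\lceil\sqrt c\,\rceil,\qquad\kappa=cm-\binom m3 .$$
*Then $\mathrm{CH}_d(X)$ is generated by classes of Cohen-Macaulay subvarieties that have rational singularities outside a closed subset of dimension at most $d-\kappa$.*

*In particular, $\mathrm{CH}_d(X)$ is generated by subvarieties with rational singularities if $d<2c$ or $d\le\frac56c^{3/2}$. For $c\le2$ this holds for every $d$.*

*Proof.* The cases $d=0$ and $c\le1$ are clear. The generators found above for $c=2$ have rational singularities, by Theorem 3.2 with $V=\emptyset$.

Let $c\ge3$, and consider $f:\mathcal V\to\mathcal X=X\times S$ as in Lemma 3.1. By Proposition 1.4(b) with $g=2$, Setting 2.1 applies to this map. We obtain
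$$f_*[\mathcal V]=[\mathcal D_0]-[\mathcal Z'],$$
where $\mathcal Z'$ is Cohen-Macaulay and $\mathcal D_0$ has rational singularities.

Let $\mathcal X^\circ$ be the open set over which the fibres have length at most $m$. By Proposition 1.4(b) with $g=m+1$, its complement has codimension at least $c+\kappa$. For $2\le g\le m$, the integer $e=c-\binom{g-1}2$ satisfies
$$2e-(c+g)=c-(g-1)^2-1\ge0,$$
because $(m-1)^2<c$. By Lemma 3.1 and Theorem 3.2, $\mathcal Z'\cap\mathcal X^\circ$ has rational singularities.

Now restrict to $X\times\{s\}$ for general $s$. By generic flatness, $\mathcal Z'_s$ is Cohen-Macaulay and
$$f_{s*}[V_s]=[\mathcal D_{0,s}]-[\mathcal Z'_s].$$
By (R3), $\mathcal D_{0,s}$ has rational singularities, and so does $\mathcal Z'_s$ outside a set of dimension at most $d-\kappa$. Since the classes $f_{s*}[V_s]$ generate $\mathrm{CH}_d(X)$, the first assertion follows.

Finally, $(m-1)(m-2)<c$ gives $\kappa>\frac56cm\ge\frac56c^{3/2}$. It also gives $\kappa>2c$ for $m\ge3$, while $\kappa=2c$ for $m=2$. $\square$

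*Remark 4.4.* Two questions remain beyond this method. For $d=c\ge4$, the singularity in Proposition 2.4 is not a complete intersection, and general links have singular points of their own. We therefore do not decide smoothability for $d=c=4$ or $5$. Nor do we know whether subvarieties with rational singularities generate $\mathrm{CH}_d(X)$ for all $d$ and $c$. Our restriction comes from the length of the fibres of $f_s$, which can be very large for general maps when $d\gg c$ (see [BE]).
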